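\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ze}{\zeta}
\newcommand{\w}{\wedge}
\newcommand{\pa}{\partial}

\begin{document}

\begin{center}
{\Large\bf Gravitational Dressing of Hypermultiplet\\[2mm] Metrics without Isometries}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The quaternionic metric of the universal hypermultiplet becomes hyper-K\"ahler when gravity is decoupled. We solve the inverse problem of gravitational dressing by giving a necessary and sufficient condition for a four-dimensional hyper-K\"ahler metric to be a smooth limit of quaternionic metrics. No isometry is assumed, and the topology is arbitrary. The condition involves only the periods of the K\"ahler forms and the fundamental group. It shows that the Ooguri-Vafa D-instanton metric can be dressed precisely away from its singular fibre. Among the non-flat gravitational instantons, only Taub-NUT, Atiyah-Hitchin and the double cover of the latter can be dressed. For any number of hypermultiplets we construct a dressing of every holomorphically convex target space with exact K\"ahler forms. A secondary cohomology class shows that the convexity assumption cannot be dropped for two hypermultiplets.
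\end{abstract}

\section{Introduction}

Every Calabi-Yau compactification of the type-IIA superstring contains the {\it Universal Hypermultiplet} (UH), whose moduli space metric is corrected by membrane and fivebrane instantons \cite{bbs}. With local N=2 supersymmetry, the target space of $n$ hypermultiplets is a quaternionic (i.e.\ quaternion-K\"ahler) manifold of dimension $4n$. Its scalar curvature is negative and proportional to Newton's constant \cite{bw}. With rigid supersymmetry the target space is hyper-K\"ahler. Instanton sums are much easier in the rigid theory, the standard example being the Ooguri-Vafa metric \cite{ov}. One therefore wants to know which hyper-K\"ahler metrics survive when Newton's constant is switched on.

Ketov \cite{ketov} called this process {\it gravitational dressing} and used it to obtain exact UH metrics. His mechanism takes the solution of the $SU(\infty)$ Toda equation attached to a hyper-K\"ahler metric with a rotational isometry, and inserts it into Tod's form of a quaternionic metric. It is local, and it needs the isometry.

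Much more is now known in the presence of a Killing vector. The quaternionic four-metrics with two commuting isometries were found in ref.~\cite{cp}, and the UH metric with mutually local D-instantons in ref.~\cite{ab}. Fivebrane corrections, which break all continuous isometries, were computed to linear order in ref.~\cite{abe}. The Toda mechanism became the four-dimensional case of the hyper-K\"ahler/quaternionic correspondence \cite{hay}. Antoniadis, Derendinger, Petropoulos and Siampos \cite{adps} showed that it is inverse to a decoupling limit, and found further limits with a translational isometry. Rigid limits of c-map spaces and of their instanton corrections were studied in ref.~\cite{rig}.

Without isometries, the local prepotentials of harmonic superspace describe both geometries \cite{gio}, but they do not decide whether a dressing exists globally. There are also global constructions that add one more hypermultiplet \cite{fow}. On the negative side, Fine \cite{fine} proved that a hyper-K\"ahler limit of quaternionic four-manifolds contains no holomorphic two-sphere. This theorem and ref.~\cite{adps} are the closest predecessors of our work. In N=1 supersymmetry the corresponding problem is governed by exactness of the K\"ahler form \cite{ks}. To our knowledge, no necessary and sufficient condition was known for N=2, even for one hypermultiplet.

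We prove the following.
\begin{itemize}
\item[(i)] A compact domain $D$ in an arbitrary hyper-K\"ahler four-manifold can be dressed if and only if its periods obey the conditions (\ref{conda}) and (\ref{condb}) below. When $b_1(D)=0$, they say that the three K\"ahler forms are exact. The dressed metric is then a convergent power series in Newton's constant.
\item[(ii)] The Ooguri-Vafa metric can be dressed over a region of its base if and only if the region avoids the singular fibre.
\item[(iii)] A non-flat gravitational instanton can be dressed if and only if it is Taub-NUT, Atiyah-Hitchin or the double cover of Atiyah-Hitchin. All three are limits of complete quaternionic manifolds of negative scalar curvature.
\item[(iv)] In any dimension $4n$, a hyper-K\"ahler manifold with exact K\"ahler forms can be dressed if it is holomorphically convex in each of its complex structures. Exactness is necessary when $\pi_1$ is finitely generated and $b_1=0$.
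\item[(v)] There is a two-connected hyper-K\"ahler eight-manifold that cannot be dressed. Hence (i) is special to one hypermultiplet, and convexity cannot be omitted from (iv).
\end{itemize}
The main results are the existence statements in (i) and (iv).

In sect.~2 we write the quaternionic condition as an equation for an $SU(2)$ gauge field. The period conditions are derived in sect.~3 and proved sufficient in sect.~4. They are applied to D-instantons in sect.~5 and to gravitational instantons in sect.~6. Statements (iv) and (v) are proved in sects.~7 and 8, and sect.~9 is our conclusion. Appendix A contains an algebraic lemma, and Appendix B a construction of almost flat gauge fields.

\section{Quaternionic metrics as $SU(2)$ gauge fields}

We identify $SU(2)$ with the unit quaternions, and $\R^3$ with the imaginary quaternions $v=\sum v_i\tau_i$, where $\tau_1\tau_2=\tau_3$. Thus $vw-wv=2\,v\times w$.

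An $\R^3$-valued two-form $\om$ on a $4n$-manifold is a {\it quaternionic triple} if $\om_i=g(J_i\cdot,\cdot)$, where $g$ is a Riemannian metric and the $J_i$ are almost complex structures with $J_1J_2=J_3$. Regarding the forms as maps $T\to T^*$, we recover the metric as $g=-\om_1\om_3^{-1}\om_2$. The triple is hyper-K\"ahler when $d\om=0$.

To $v\in\R^3$ we attach the polynomial
\begin{equation}
v(\ze)=(v_1+iv_2)+2iv_3\,\ze+(v_1-iv_2)\,\ze^2 .
\end{equation}
The fields $v(\ze)\pa_\ze$ are exactly the holomorphic vector fields on $\CP$ that are real with respect to the antipodal map $\ze\to-1/\bar\ze$. A prime will denote $\pa_\ze$. By Appendix A, a triple sufficiently close to a quaternionic one is itself quaternionic if and only if
\begin{equation}\label{alg}
\om(\ze)^{n+1}=0\qquad\text{for all }\ze .
\end{equation}
For $n=1$ this says that the traceless part of the matrix $\om_i\w\om_j$ vanishes.

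On a quaternionic manifold the Levi-Civita connection preserves the span of a local quaternionic triple $\om$. It acts on this span through an $\R^3$-valued gauge field $A$, and one has \cite{bw,besse}
\begin{equation}\label{F}
F\equiv dA+A\w A=\la\,\om,\qquad R=-8n(n+2)\la\neq0 ,
\end{equation}
where $R$ is the scalar curvature. In components $F_1=dA_1+2A_2\w A_3$, and cyclically. This is the same as
\begin{equation}\label{Fz}
F(\ze)=dA(\ze)-A(\ze)\w A'(\ze),
\end{equation}
with $d$ taken at fixed $\ze$. For $n=1$, quaternionic means Einstein with anti-self-dual Weyl tensor, and $\om$ is a frame of self-dual forms. Supergravity requires $\la>0$, and $\la$ is then a multiple of Newton's constant. We treat both signs.

We use the known converse: {\it if $\la\ne0$ is a constant and $F/\la$ is a quaternionic triple, then its metric is quaternionic, with $R=-8n(n+2)\la$.} For $n=1$ this is the result of ref.~\cite{cjd}. For $n\geq2$ the Bianchi identity shows that $\sum\om_i\w\om_i$ is closed and that the $\om_i$ generate a differential ideal. These are the hypotheses of Swann's theorem \cite{swann}, which says that the metric is then quaternionic. The Bianchi identity determines $A$ from $\om$, so $A$ is the Levi-Civita gauge field.

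Let $(X,g,\om)$ be a connected hyper-K\"ahler manifold, not necessarily complete. By a {\it domain} we mean a compact connected submanifold $D\subset X$ of codimension zero with non-empty smooth boundary. We write $D^+$ for $D$ with a small outer collar attached.

A {\it dressing} of $D$ of sign $\epsilon=\pm1$ is a sequence of quaternionic structures $(g_m,\om_m)$ on $D$, with $\epsilon\la_m>0$, that converges to $(g,\om)$ in $C^\infty$. We say that $X$ can be dressed if all its domains can. For $n=1$ it is enough to ask that $g_m\to g$, since convergent self-dual frames are then obtained by projection and orthonormalization. In a dressing the Levi-Civita connections converge, so that
\begin{equation}\label{lim}
\la_m\to0,\qquad A_m\to0,\qquad F_m/\la_m\to\om\qquad\text{in }C^\infty .
\end{equation}
We usually omit the index $m$.

\section{Wilson loops and the period conditions}

In this section $n$ is arbitrary, and we use nothing but eq.~(\ref{lim}). Define the holonomy along a path $\gamma$ by $\dot h=hA(\dot\gamma)$ and $h(0)=1$. For a family $\gamma_s(t)$ of loops with a common base point one has
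\begin{equation}
\pa_sh(s,1)\,h(s,1)^{-1}=\int_0^1h\,F(\pa_s,\pa_t)\,h^{-1}dt ,
\end{equation}
because the integrand is the $t$-derivative of $(\pa_sh-hA(\pa_s))h^{-1}$. By eq.~(\ref{lim}), $h\to1$ uniformly. For any fixed smooth map of a disc $\Delta$ into $D$ we therefore get
\begin{equation}\label{hol}
h(\pa\Delta)=1+\la\int_\Delta\om+o(\la).
\end{equation}
A sphere is a disc with constant boundary. Hence the first necessary condition is
\begin{equation}\label{conda}
\int_{S^2}\om=0\qquad\text{for every smooth map }S^2\to D .
\end{equation}
For holomorphic spheres and $n=1$ this is Fine's obstruction \cite{fine}.

Now choose a finite presentation $\pi_1(D)=\langle x_1,\dots,x_p\,|\,r_1,\dots,r_q\rangle$. Choose also based loops $\gamma_a$ representing the $x_a$, and discs $\Delta_b$ bounded by the loops $r_b(\gamma)$. Put $P_b=\int_{\Delta_b}\om\in\R^3$. Taking $u_a=h(\gamma_a)$ in eq.~(\ref{hol}), we obtain the second necessary condition: {\it there are sequences of unit quaternions $u_a\to1$ and of numbers $\la\to0$, with $\epsilon\la>0$, such that}
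\begin{equation}\label{condb}
\frac{r_b(u_1,\dots,u_p)-1}{\la}\longrightarrow P_b,\qquad b=1,\dots,q .
\end{equation}
The vectors $(P_b)$ obeying this condition form a cone in $\R^{3q}$ that depends only on $\epsilon$ and the presentation. The cone is closed, by a diagonal argument.

When there are no harmonic one-forms to perturb, these conditions simplify: {\it if $D$ can be dressed and $b_1(D)=0$, then $\om$ is exact on $D$.} Indeed, let $N_{ba}$ be the exponent sum of $x_a$ in $r_b$. This matrix gives the derivative of $u\mapsto(r_b(u))$ at $u=1$, and it has rank $p$ because $b_1=0$. So eq.~(\ref{condb}) forces $u_a=1+O(\la)$. By eq.~(\ref{hol}), every fixed loop then has holonomy $1+O(\la)$. Any integral two-cycle is represented by a closed surface. Cutting it open gives a disc bounded by a product of commutators, whose holonomy is $1+O(\la^2)$. By eq.~(\ref{hol}), the period of $\om$ vanishes.

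The same holds for $X$ if $\pi_1(X)$ is finitely generated and $b_1(X)=0$. Finitely many relations suffice to make $N_{ba}$ of rank $p$. For a given cycle the argument thus involves finitely many loops and discs, and they lie in one domain.

\section{Dressing of a single hypermultiplet}

We now prove statement (i): {\it a domain $D$ in a hyper-K\"ahler four-manifold has a dressing of sign $\epsilon$ if and only if eqs.~(\ref{conda}) and (\ref{condb}) hold.} It is enough to check eq.~(\ref{condb}) for one presentation.

Necessity was shown in sect.~3. Assume both conditions. They also hold on $D^+$, which retracts onto $D$. In Appendix B we construct from them gauge fields $\tilde A$ on $D^+$ with
\begin{equation}\label{approx}
\tilde A\to0,\qquad \tilde\om\equiv\tilde F/\la\to\om\qquad\text{in }C^\infty(D^+),
\end{equation}
where $\la\to0$ has the sign $\epsilon$. It remains to correct $\tilde A$ so that eq.~(\ref{alg}) holds exactly.

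For a triple $\eta$, let $Q(\eta)$ be the traceless part of the matrix $\eta_i\w\eta_j/(\om_1\w\om_1)$. We take
\begin{equation}\label{ansatz}
A=\tilde A+\la b,\qquad b_i=d^*\Big(\sum_j\phi_{ij}\om_j\Big),
\end{equation}
where $\phi$ is a symmetric traceless matrix of functions vanishing on $\pa D^+$, and $d^*$ refers to $g$. This form of $b$ is borrowed from the deformation theory of hyper-K\"ahler triples, see e.g.\ ref.~\cite{sz}. The equation to be solved is
\begin{equation}\label{main}
Q\big(\tilde\om+db+\tilde A\w b+b\w\tilde A+\la\,b\w b\big)=0 .
\end{equation}
Fix a H\"older exponent $0<\nu<1$. The left-hand side is a continuous polynomial map of $\phi\in C^{2,\nu}$ and of the parameters $(\tilde\om,\tilde A,\la)\in C^\nu\times C^\nu\times\R$, with values in $C^\nu$. It vanishes at $\phi=0$, $(\tilde\om,\tilde A,\la)=(\om,0,0)$.

Let us compute its $\phi$-derivative at this point. For a self-dual form $\beta$ one has $d^*d\beta=*\,dd^*\beta$. So the self-dual part of $dd^*\beta$ is $\frac12\Box\beta$, where $\Box$ is the Hodge Laplacian. Since the $\om_j$ are parallel,
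\begin{equation}
db_i\w\om_j=\tfrac12(\Box\phi_{ij})\,\om_1\w\om_1 .
\end{equation}
The derivative is therefore $\phi\mapsto\Box\phi$. This is five copies of the scalar Dirichlet Laplacian, which is invertible. The implicit function theorem gives a solution $\phi$ of eq.~(\ref{main}) for all large $m$, and $\phi\to0$ in $C^{2,\nu}(D^+)$.

Along these solutions eq.~(\ref{main}) is a smooth elliptic system whose principal part tends to $\Box$. The interior Schauder estimates, applied first to difference quotients and then to derivatives, bound $\phi$ in every $C^k(D)$ uniformly in $m$. Hence $\phi\to0$ in $C^\infty(D)$. The triple $F/\la$ of the field (\ref{ansatz}) thus converges to $\om$ and obeys eq.~(\ref{alg}). By sect.~2 it defines a dressing of $D$. This completes the proof.

More can be said when $\om=da$ is exact. We may then take $\tilde A=\la a$ and $\tilde\om=\om+\la\,a\w a$, for all small $\la$ of either sign. The analytic implicit function theorem shows that $\phi=\la\phi^{(1)}+\la^2\phi^{(2)}+\dots$ converges in $C^{2,\nu}$. Each coefficient solves a Poisson equation. For instance,
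\begin{equation}
\Box\phi^{(1)}_{ij}=-\left[\frac{(a\w a)_i\w\om_j+(a\w a)_j\w\om_i}{\om_1\w\om_1}\right]_{\rm traceless}.
\end{equation}
The metric is a rational function of the triple, so it is a convergent power series in $\la$ too.

Symmetries are not needed here, but they can be kept. Let a compact group of orientation-preserving isometries of $X$ preserve $D$. It acts on the triple by constant rotations. Choose the collar invariant, and make $a$ equivariant by averaging. The uniqueness of the small solution $\phi$ then implies that the dressed metrics are invariant.

\section{D-instantons and Ooguri-Vafa metric}

Periodic scalars make the fundamental group infinite. Exactness is then no longer necessary, and eq.~(\ref{condb}) has to be evaluated. We do this for three aspherical homotopy types, for which eq.~(\ref{conda}) is empty. With $v_a={\rm Im}\,u_a$, the group commutator is
\begin{equation}\label{comm}
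[u_a,u_b]\equiv u_au_bu_a^{-1}u_b^{-1}=1+2(v_a\times v_b)\,u_a^{-1}u_b^{-1} .
\end{equation}

Let $D$ be homotopy equivalent to $T^2$. There is one relation, $[x_1,x_2]$, and one period vector $P$. Choose $v,w$ with $2\,v\times w=\epsilon P$. Then $u_1=e^{sv}$, $u_2=e^{sw}$ and $\la=\epsilon s^2$ satisfy eq.~(\ref{condb}) as $s\to0$. So $D$ can be dressed with either sign. This covers a neighbourhood of a smooth elliptic fibre in any hyper-K\"ahler four-manifold.

Let $D$ be homotopy equivalent to $T^3$. By eq.~(\ref{comm}), the condition reads $2\,v_a\times v_b/\la\to P_{ab}$. The three vector products form the cofactor matrix of $(v_1,v_2,v_3)$, whose determinant is a square. Conversely, every $3\times3$ matrix of positive determinant is a cofactor matrix. Since the cone is closed, $D$ has a dressing of sign $\epsilon$ if and only if
\begin{equation}
\epsilon\,\det(P_{23},P_{31},P_{12})\geq0 .
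\end{equation}
For the flat cylinder $\R\times T^3$ the periods form the cofactor matrix of the lattice, so the determinant is positive. The cylinder can be dressed only with the sign required by supergravity, as it is by a hyperbolic cusp. This obstruction is not detected by spheres.

Let $D$ be homotopy equivalent to the Heisenberg nilmanifold. The relations are $r_a=[x_a,[x_1,x_2]]$ for $a=1,2$. With $u_1=e^{sv}$, $u_2=e^{sw}$ and $\la=s^3$, eq.~(\ref{condb}) holds for
\begin{equation}
P_1=4\,v\times(v\times w),\qquad P_2=4\,w\times(v\times w).
\end{equation}
This map turns the pair $(v,w)$ through a right angle in its plane and multiplies it by $4|v\times w|$. So every linearly independent pair $(P_1,P_2)$ occurs, and by closedness every pair is allowed. Hence $D$ can always be dressed, with either sign. The holonomies differ from $1$ by terms of order $\la^{1/3}$. The same power appears in the Heisenberg-invariant limit of ref.~\cite{adps}.

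The Ooguri-Vafa metric \cite{ov} is
\begin{equation}
ds^2=W^{-1}(dt+\Theta)^2+W(dy_1^2+dy_2^2+dy_3^2),\qquad d\Theta=*dW .
\end{equation}
Here $t$ and $y_3$ are periodic, and $W$ is the potential of one charge per period on the $y_3$-axis. The Fourier modes of $W$ in $y_3$ are the D-instantons. The projection to a disc in the $(y_1,y_2)$-plane is a holomorphic elliptic fibration with one nodal fibre, over the origin. The monodromy is $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ \cite{gw}.

Let $B$ be a compact connected region of the disc with smooth boundary. If $B$ avoids the origin, it lies in an annulus around the origin. The preimage of this annulus has the Heisenberg homotopy type and can be dressed. If $B$ contains the origin, its preimage contains the nodal fibre. This is the image of a holomorphic sphere and violates eq.~(\ref{conda}). Thus {\it the Ooguri-Vafa metric over $B$, with all its instanton terms, can be dressed if and only if $B$ avoids the origin.} This is statement (ii).

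\section{Gravitational instantons and complete UH metrics}

Let $X$ be a non-flat gravitational instanton, i.e.\ a complete non-compact hyper-K\"ahler four-manifold with square-integrable, non-zero curvature. Sun and Zhang \cite{sz} proved that $X$ is of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$. We combine eq.~(\ref{conda}) with the known structure of each type.

In the last four cases $X$ is, in a suitable complex structure, a rational elliptic surface with one fibre removed \cite{cc3,cv,alh}. Such a surface has Euler number 12, while a single fibre has Euler number at most 10. So another singular fibre lies in $X$. It contains a rational curve, and eq.~(\ref{conda}) fails.

The ALE spaces, and the ALF spaces of types $A_k$ with $k\geq1$ and $D_k$ with $k\geq2$, contain spheres of self-intersection $-2$. By the Torelli theorems \cite{kron,cc2}, the three periods of a smooth metric cannot all vanish on such a sphere. Again eq.~(\ref{conda}) fails. The ALE case is due to Fine \cite{fine}.

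The remaining ALF types are $A_0$, which is Taub-NUT, $D_0$, which is Atiyah-Hitchin, and $D_1$ \cite{cc2}. A $D_1$ space retracts onto a sphere, and its metric is determined by the period vector of this sphere and the length of the asymptotic circle \cite{cc2}. Zero period gives the double cover of Atiyah-Hitchin. Non-zero periods give Dancer's metrics \cite{dan}, which therefore cannot be dressed.

On each of the three surviving spaces, an isometric action of $SU(2)$ rotates the triple \cite{ah}. A connected group acts trivially on cohomology, so $\om$ is exact. By sect.~4 these spaces can be dressed with either sign.

To finish the proof of (iii), we show that exactness makes the Toda mechanism global. Locally the following metric is that of refs.~\cite{ketov,hay,adps}. What has to be checked is its smoothness and completeness.

Let $K$ generate a circle subgroup with ${\cal L}_K\om_2=\om_1$, ${\cal L}_K\om_1=-\om_2$ and ${\cal L}_K\om_3=0$. Choose an invariant primitive $a_3$ of $\om_3$, and put $a_1=\iota_K\om_2$ and $a_2=-\iota_K\om_1$. Then $da=\om$. For $\la>0$ define
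\begin{equation}\label{expl}
A=\frac{\la\,a}{\rho},\qquad \rho=1-2\la z,\qquad z=a_3(K),
\end{equation}
on the open set $X_\la=\{\rho>0\}$. The field $A$ is smooth there.

Where $N=|K|\neq0$, take the orthonormal frame with $e_i=J_ie_0$ and $K=Ne_3$. Then $\om_1=e^0\w e^1+e^2\w e^3$, and cyclically. Moreover $dz=Ne^0$, $a_1=Ne^1$ and $a_2=Ne^2$. With $H=\rho+2\la N^2$ and $E=\rho\,e^3+2\la Na_3$ we find
\begin{equation}
\begin{aligned}
\rho^2F_1/\la&=H\,e^0\w e^1+e^2\w E,\\
\rho^2F_2/\la&=H\,e^0\w e^2+E\w e^1,\\
\rho^2F_3/\la&=e^0\w E+H\,e^1\w e^2 .
\end{aligned}
\end{equation}
Here $H>0$ and $E(e_3)=\rho+2\la z=1$. So $F/\la$ is a quaternionic triple, with the metric
\begin{equation}\label{gl}
g_\la=\frac1{\rho^2}\Big[H\big((e^0)^2+(e^1)^2+(e^2)^2\big)+H^{-1}E^2\Big].
\end{equation}
At a zero of $K$ we have $F/\la=\om/\rho$, which is also quaternionic. Hence $g_\la$ is a smooth quaternionic metric on all of $X_\la$, with $R=-24\la$. As $\la\to0$, the sets $X_\la$ exhaust $X$ and $g_\la\to g$.

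For a tangent vector $v$, let $v^\perp$ be its component $g$-orthogonal to $K$. Since $H\geq2\la N^2$ and $H\geq\rho$, eq.~(\ref{gl}) gives
\begin{equation}
|d\log\rho\,(v)|^2\leq2\la\,g_\la(v,v),\qquad g(v^\perp,v^\perp)\leq\rho\,g_\la(v,v).
\end{equation}
Consider a curve of finite $g_\la$-length. By the first inequality, $\rho$ stays between two positive constants along it. By the second, its $g$-distance from a fixed orbit of $K$ stays bounded, because this distance is a $K$-invariant 1-Lipschitz function. The orbit is compact and $X$ is complete, so the curve stays in a compact subset of $X_\la$. Thus every component of $(X_\la,g_\la)$ is complete.

\section{Several hypermultiplets and twistor lines}

For $n\geq2$ eq.~(\ref{alg}) is overdetermined, and the method of sect.~4 does not apply. We prove instead the following. {\it Let $X$ be a hyper-K\"ahler $4n$-manifold with $\om=da$, which is holomorphically convex in each of its complex structures. Then every domain $D\subset X$ carries a smooth family of triples $\om_\la$, $|\la|<\la_0(D)$, with $\om_0=\om$, whose metrics for $\la\neq0$ are quaternionic with $R=-8n(n+2)\la$.} Together with sect.~3, this gives statement (iv).

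The idea is to write down an exact contact form on the twistor space of $X$. The passage from a contact form to a metric is the inverse twistor construction \cite{leb}. We carry it out directly, in order to control the limit $\la\to0$.

Recall \cite{hklr} that $Z=X\times\CP$ is a complex manifold with
\begin{equation}
T^{0,1}Z=L\oplus\C\,\pa_{\bar\ze},\qquad L=\ker\om(\ze)\subset T_\C X .
\end{equation}
The map $\sigma(x,\ze)=(x,-1/\bar\ze)$ is antiholomorphic. The twistor lines $\{x\}\times\CP$ are holomorphic, and $TZ$ restricts to ${\cal O}(2)\oplus{\cal O}(1)^{2n}$ on them. From now on $d$ acts on all the variables of $Z$.

We first construct smooth functions $f$ and $k$ on $D^+\times\CP$ such that
\begin{equation}\label{fk}
a(\ze)-df\quad\text{and}\quad a'(\ze)-dk\qquad\text{vanish on }L .
\end{equation}
Under the change of chart $\ze\to-1/\ze$, the pair $(a(\ze),a'(\ze))$ and the pair $(f,k)$ transform by the same rule,
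\begin{equation}\label{rule}
(f,k)\to(f/\ze^2,\;k-2f/\ze).
\end{equation}
More precisely, then, $(f,k)$ is a section of a rank-two bundle pulled back from $\CP$.

Each fibre $X\times\{\ze_0\}$ has an exact K\"ahler form, so it has no compact analytic subset of positive dimension. Being holomorphically convex, it is Stein. By Siu's theorem that a Stein subvariety has a Stein neighbourhood \cite{siu}, it has such a neighbourhood in $Z$. Now
\begin{equation}
d\,a(\ze)=\om(\ze)+d\ze\w a'(\ze),\qquad d\,a'(\ze)=\om'(\ze)+d\ze\w a''(\ze).
\end{equation}
Neither form has a $(0,2)$ part. For $\om'(\ze)$ this follows from $\om(\ze)^n\w\om'(\ze)=0$, which is the derivative of eq.~(\ref{alg}). The $(0,1)$ parts of $a(\ze)$ and $a'(\ze)$ are therefore $\bar\pa$-closed, and hence $\bar\pa$-exact on the Stein neighbourhood. This solves eq.~(\ref{fk}) on the product of $D^+$ with a small disc around $\ze_0$.

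Equation (\ref{fk}) contains only derivatives along $X$. So the local solutions can be combined with a partition of unity on $\CP$. The resulting affine space of solutions is preserved by the involution
\begin{equation}
(f,k)\mapsto\big(\ze^2\,\overline{\sigma^*f},\;\overline{\sigma^*k}+2\ze\,\overline{\sigma^*f}\big),
\end{equation}
which fixes $(a(\ze),a'(\ze))$. By averaging, we take $(f,k)$ to be fixed too.

Our contact form is
\begin{equation}\label{theta}
\theta=d\ze+\la\,\alpha,\qquad\alpha=a(\ze)-df+k\,d\ze .
\end{equation}
By eq.~(\ref{rule}), a change of chart divides $\alpha$ and $\theta$ by $\ze^2$. Both are real, in the sense that $\ze^2\,\overline{\sigma^*\alpha}=\alpha$ and $\ze^2\,\overline{\sigma^*\theta}=\theta$. Furthermore
\begin{equation}
d\alpha=\om(\ze)+d\ze\w\big(a'(\ze)-dk\big).
\end{equation}
Let $\Omega_\la$ be the restriction of $d\alpha$ to $\ker\theta\subset T_\C Z$. It too is divided by $\ze^2$ under a change of chart, since $d\ze\w\alpha=\theta\w\alpha$.

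By eq.~(\ref{fk}), $L$ lies in $\ker\theta$ and in the kernel of $d\alpha$. So $\Omega_\la$ descends to $\ker\theta/L$, which has the odd dimension $2n+1$. Its rank is thus at most $2n$, {\it for every $\la$}. This is why eq.~(\ref{theta}) needs no higher-order corrections.

At $\la=0$ the form is $\om(\ze)$, which has rank $2n$ and kernel $T^{0,1}Z$. For small $\la$ the kernel of $\Omega_\la$ therefore has dimension $2n+1$ and is transverse to its conjugate. It is the $(0,1)$ bundle of an almost complex structure ${\cal J}_\la$ on $D^+\times\CP$. This structure depends smoothly on $\la$, and $\sigma$ is antiholomorphic for it.

Next we deform the twistor lines. For $x\in D$, write a nearby map $\CP\to Z$ as $\exp\xi$, using the product metric. Here $\xi$ is a $\sigma$-invariant section of $TZ$ along $\{x\}\times\CP$, taken $L^2$-orthogonal to the holomorphic sections. At $\xi=0$, $\la=0$, the linearization of the ${\cal J}_\la$-Cauchy-Riemann equation is the $\bar\pa$-operator of ${\cal O}(2)\oplus{\cal O}(1)^{2n}$ \cite{ms}. It is surjective because $H^1$ vanishes, and it commutes with $\sigma$. So it maps our space of sections isomorphically onto the $\sigma$-invariant $(0,1)$-forms, in every H\"older class. The implicit function theorem and elliptic regularity now give, for small $\la$, a smooth family of maps
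\begin{equation}
\Phi_\la:\;D\times\CP\to D^+\times\CP,\qquad\Phi_0={\rm id},\qquad\Phi_\la\sigma=\sigma\Phi_\la ,
\end{equation}
such that each $\Phi_\la(x,\cdot)$ is ${\cal J}_\la$-holomorphic.

The vector $d\Phi_\la(\pa_{\bar\ze})$ lies in $\ker\theta$, so $\Phi_\la^*\theta$ has no $d\bar\ze$ component. Its $d\ze$ component $c$ is close to one. Hence
\begin{equation}
\vartheta\equiv c^{-1}\Phi_\la^*\theta=d\ze+B ,
\end{equation}
where $B\,\pa_\ze$ is a one-form along $D$ with values in $T^{1,0}\CP$. On $\ker\vartheta$ we have
\begin{equation}\label{dv}
d\vartheta=\la\,c^{-1}\Phi_\la^*\Omega_\la .
\end{equation}
Since $d\Phi_\la(\pa_{\bar\ze})$ is in the kernel of $\Omega_\la$, the form $\iota_{\pa_{\bar\ze}}d\vartheta=\pa_{\bar\ze}B$ is a multiple of $\vartheta$. It has no $d\ze$ component, so it vanishes. Thus $B\,\pa_\ze$ is holomorphic on $\CP$. It is also real, and therefore $B=A(\ze)$ for an $\R^3$-valued one-form $A$ on $D$.

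By eq.~(\ref{Fz}), $d\vartheta=F(\ze)$ on $\ker\vartheta$, and $\ker\vartheta$ projects onto $T_\C D$. Equation (\ref{dv}) now shows two things. First, $F(\ze)^{n+1}=0$. Second, $\om_\la=F/\la$ extends smoothly to $\la=0$, where it equals $\om$. By sect.~2, the triple $\om_\la$ defines the required quaternionic metric for small $\la\ne0$. This completes the proof.

For example, the moduli space of $SU(2)$ monopoles of any charge satisfies the hypotheses. It is an affine variety of rational maps in each complex structure, and its triple is rotated by $SO(3)$ \cite{ah}. So does any hyper-K\"ahler manifold with a smooth exhaustion function of positive definite Hessian. Such a manifold is contractible, and it is Stein in each complex structure.

\section{A secondary obstruction}

Let $D$ be dressed, and let $Y\to D$ be a smooth map from a closed connected oriented manifold of dimension $2n+2$, with $b_1(Y)=0$. We claim that $\om=da$ on $Y$, and that
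\begin{equation}\label{sec}
\int_Y\om(\ze)^n\w a(\ze)\w a'(\ze)=0\qquad\text{for all }\ze .
\end{equation}
The integral does not depend on the primitive $a$. Indeed, two primitives differ by an exact form, and one integrates by parts using $\om(\ze)^{n+1}=\om(\ze)^n\w\om'(\ze)=0$.

Pull the gauge fields back to $Y$ and fix a metric there. Since $A\to0$, the implicit function theorem gives gauge transformations, tending to $1$ in $C^{2,\nu}$, after which $d^*A=0$. They rotate the triple pointwise, so they preserve $F(\ze)^{n+1}=0$. As $b_1(Y)=0$, we have
\begin{equation}
\|A\|_{C^{1,\nu}}\leq C\|dA\|_{C^\nu}\leq C'\big(|\la|+\|A\|^2_{C^{1,\nu}}\big).
\end{equation}
Hence $A=O(\la)$, and along a subsequence $A/\la$ converges in $C^1$ to a primitive $a$ of $\om$. By eq.~(\ref{Fz}),
\begin{equation}
0=F(\ze)^{n+1}=(dA(\ze))^{n+1}-(n+1)\,(dA(\ze))^n\w A(\ze)\w A'(\ze).
\end{equation}
The first term on the right integrates to zero. Dividing by $\la^{n+2}$ and passing to the limit gives eq.~(\ref{sec}).

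When $\om$ is exact on $X$, the integrand of eq.~(\ref{sec}) is a closed form of degree $2n+2$. Its class vanishes on an open four-manifold and on a Stein manifold, in agreement with sects.~4 and 7. It need not vanish in general.

To see this, let $\sigma_i$ be invariant forms on $S^3$ with $d\sigma_1=\sigma_2\w\sigma_3$, and cyclically. For constants $c_i\geq0$ put
\begin{equation}
a_i=\sqrt{s+c_i}\;\sigma_i\qquad\text{on }S^3\times\{s>0\}.
\end{equation}
Then $da$ is a closed quaternionic triple, with $da_i\w da_j=\delta_{ij}\,ds\w\sigma_1\w\sigma_2\w\sigma_3$. These are the hyper-K\"ahler metrics of ref.~\cite{bgpp}. With $V=\int_{S^3}\sigma_1\w\sigma_2\w\sigma_3$, we have
\begin{equation}
q(\ze)\equiv\int_{S^3}a(\ze)\w da(\ze)=V\big[c_1(1+\ze^2)^2-c_2(1-\ze^2)^2-4c_3\ze^2\big].
\end{equation}
Let $X$ be the product of two such spaces, with the sum of their triples, and let $Y=S^3\times S^3$. On $Y$ the form $\om(\ze)^2$ is twice the product of the forms of the two factors. Using $q'=2\int_{S^3}a'(\ze)\w da(\ze)$, we get
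\begin{equation}
\int_Y\om(\ze)^2\w a(\ze)\w a'(\ze)=q_1q_2'-q_1'q_2 .
\end{equation}
Take $c=(0,0,1)$ in the first factor and $c=(1,0,0)$ in the second. Then $q_1=-4V\ze^2$ and $q_2=V(1+\ze^2)^2$ are not proportional, so their Wronskian is not zero. Thus no domain containing $Y$ can be dressed with either sign, although $\pi_1(X)=\pi_2(X)=0$. This proves statement (v).

\section{Conclusion}

For one hypermultiplet, gravitational dressing does not depend on isometries or on integrability. It is possible exactly when the periods of the three K\"ahler forms can be reproduced by the Wilson loops of an almost flat $SU(2)$ gauge field. On a simply connected target space this means exactness, as in N=1 supersymmetry. Periodic scalars allow non-zero periods, and they can select the sign of the scalar curvature.

For several hypermultiplets exactness is sufficient on holomorphically convex target spaces, but not in general. We do not have a complete criterion without convexity. Our results concern smooth limits, so they do not exclude limits in which some directions collapse or the quaternionic metrics are singular. They describe the metrics allowed by supersymmetry, and do not determine which of them a given Calabi-Yau compactification selects.

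\appendix
\section*{Appendix A: quaternionic triples}

If $\om$ is quaternionic, then $\om(\ze)$ is a non-degenerate $(2,0)$-form for one of its almost complex structures, and eq.~(\ref{alg}) follows.

Conversely, let $\om$ be close to a quaternionic triple and obey eq.~(\ref{alg}). At $\ze=0,\,i,\,-1$ the form $\om(\ze)$ is proportional to $\om_1+i\om_2$, $\om_2+i\om_3$ and $\om_3+i\om_1$. By closeness, each of these has rank exactly $2n$, and its kernel is transverse to the conjugate kernel. So they are of type $(2,0)$ for almost complex structures $J_3$, $J_1$ and $J_2$, respectively. In terms of maps $T\to T^*$ this reads
\[
\om_2J_3=\om_1,\qquad\om_1J_3=-\om_2,\qquad\text{and cyclically.}
\]
Hence $J_1J_3J_2=(\om_3^{-1}\om_2)(\om_2^{-1}\om_1)(\om_1^{-1}\om_3)=1$. Together with $J_i^2=-1$, this gives $J_1J_2=J_3=-J_2J_1$.

Put $g=-\om_1J_1=-\om_1\om_3^{-1}\om_2$. Then $gJ_i=\om_i$ for all $i$. Its transpose is $\om_2\om_3^{-1}\om_1=-\om_2J_2=-gJ_2^2=g$. Finally, $g$ is positive by closeness.

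\section*{Appendix B: almost flat gauge fields}

We derive eq.~(\ref{approx}) from eqs.~(\ref{conda}) and (\ref{condb}). The idea of turning an approximate representation of $\pi_1$ into an almost flat connection is due to ref.~\cite{cgm}. Here we must also prescribe the leading term of the curvature. All estimates on $D^+$ below hold in every $C^k$ norm.

Triangulate $D^+$ with the base point $o$ as a vertex. Let $V_\alpha$ be the open stars of the vertices, and $\chi_\alpha$ a subordinate smooth partition of unity. A maximal tree assigns an element of $\pi_1$ to every oriented edge $\alpha\beta$. Represent it by a fixed word in the $x_a$, using the inverse word for $\beta\alpha$. Let $U_{\alpha\beta}$ be the value of this word on the quaternions $u_a$ of eq.~(\ref{condb}), and put $U_{\alpha\alpha}=1$.

A word that is trivial in $\pi_1$ is a product of conjugates of the $r_b^{\pm1}$, so its value is $1+O(\la)$. Therefore
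\[
U_{\alpha\beta}\to1,\qquad U_{\alpha\beta}U_{\beta\gamma}=U_{\alpha\gamma}+O(\la)\quad\text{if }V_\alpha\cap V_\beta\cap V_\gamma\neq\emptyset .
\]
On $V_\alpha$ let $w_\alpha$ be the quaternion $\sum_\gamma\chi_\gamma U_{\alpha\gamma}$ divided by its norm. Then $w_\alpha\to1$, and $w_\alpha=U_{\alpha\beta}w_\beta+O(\la)$ on overlaps. The gauge field
\[
\hat A=\sum_\alpha\chi_\alpha\,w_\alpha^{-1}dw_\alpha
\]
tends to zero. On $V_\alpha$ it differs from the flat field $w_\alpha^{-1}dw_\alpha$ by $O(\la)$, so $\hat F=O(\la)$. After passing to a subsequence, $\hat F/\la$ converges in $C^\infty$ to a triple $\hat\om$. It is closed by the Bianchi identity. Equation (\ref{hol}) applies to $\hat A$ and $\hat\om$, so $\hat\om$ integrates to zero over spheres.

To find its other periods, cut the loop $\gamma_a$ into arcs lying in successive stars $V_{\alpha_0},\dots,V_{\alpha_l}$, with $\alpha_0=\alpha_l=o$. Since $w_o(o)=1$, the holonomy of $\hat A$ along $\gamma_a$ is
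\[
U_{\alpha_0\alpha_1}\cdots U_{\alpha_{l-1}\alpha_l}+O(\la)=u_a+O(\la).
\]
Along a further subsequence it equals $u_a+\la s_a+o(\la)$, with constants $s_a$. Inserting this into $r_b$, and using eqs.~(\ref{hol}) and (\ref{condb}), we get
\[
\int_{\Delta_b}\hat\om=P_b+\sum_aN_{ba}s_a .
\]
A combination $\sum y_b\Delta_b$ with $\sum_by_bN_{ba}=0$ is a cycle, and $\hat\om$ and $\om$ have equal periods on it. By Hopf's theorem $H_2(D^+)/\pi_2(D^+)=H_2(\pi_1)$, and the cycles of the presentation complex map onto $H_2(\pi_1)$ \cite{brown}. So these cycles and the spheres span $H_2(D^+,\R)$.

It follows that $\om-\hat\om=d\beta$ for a smooth $\R^3$-valued one-form $\beta$ on $D^+$. The field $\tilde A=\hat A+\la\beta$ then tends to zero, and
\[
\tilde F/\la=\hat F/\la+d\beta+\hat A\w\beta+\beta\w\hat A+\la\,\beta\w\beta\longrightarrow\om .
\]

\end{document}
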